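\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\sk}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\LARGE Locality of transience\\[1mm] for linearly reinforced walks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For the edge-reinforced random walk and the vertex-reinforced jump process, we prove that the escape probability is a continuous function of the initial weight and of the underlying transient vertex-transitive graph. It follows that both processes are recurrent at the critical weight on every vertex-transitive graph, and that the critical weight is upper semicontinuous in the graph. Along transient transitive graphs of diverging girth, the critical weight converges to that of the regular tree.
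\end{abstract}

\section{Introduction}

This paper asks whether transience of a linearly reinforced walk can be recognized in a finite part of the graph. The answer decides two questions: what happens at the critical weight, and whether transience survives when the graph is changed far from the starting point. Both questions are familiar from percolation. For reinforced walks, the difficulty is that the random conductances governing the walk have long-range correlations. A priori they could degenerate on a scale much larger than any given ball. We show that this cannot happen on transient vertex-transitive graphs. The processes are defined in Section~\ref{sec:models}, earlier work is reviewed in Section~\ref{sec:history}, and the results are stated in Section~\ref{sec:results}.

\subsection{Linearly reinforced walks}\label{sec:models}

A \emph{transitive graph} is an infinite, connected, locally finite, vertex-transitive simple graph $G=(V,E)$. We call it \emph{transient} if simple random walk on it is transient. We write $D$ for its degree, $o$ for a fixed vertex, $B_r(x)$ for the ball of radius $r$ around $x$, and $B_r=B_r(o)$.

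Given weights $W_e>0$, the vertex-reinforced jump process (VRJP) $(Y_t)$ has local times
\[
L_x(t)=1+\int_0^t1_{\{Y_s=x\}}\,ds .
\]
When at $x$, it crosses the edge $e=\{x,y\}$ at rate $W_eL_y(t)$. We treat two models with a parameter $a>0$ at the same time:
\begin{itemize}
\item[(V)] $W_e=a$ for all $e$.
\item[(E)] The $W_e$ are independent with law $\mathrm{Gamma}(a,1)$.
\end{itemize}
The symbols $\P$ and $\E$ include the average over $W$. By \cite[Theorem 1]{ST}, the jump chain in model (E) is the edge-reinforced random walk (ERRW) of Coppersmith and Diaconis. It crosses an edge with probability proportional to $a$ plus the number of previous crossings of that edge.

In either model, let $\theta(G,a)$ be the probability that the jump chain started at $o$ never returns to $o$, and set
\[
a_c(G)=\inf\{a>0:\theta(G,a)>0\}.
\]
The walk is almost surely transient if $\theta>0$ and almost surely recurrent if $\theta=0$; see Lemma~\ref{le:dichotomy}.

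\subsection{Criticality and locality}\label{sec:history}

The phase transition was first found on trees \cite{Pem,DV}. One has $a_c(G)>0$ in general \cite{ACK,ST}, and $a_c(\Z^d)<\infty$ for $d\ge3$ \cite{DSZ,ST,DST}. Poudevigne \cite{Pou} proved a monotonicity theorem which shows that the transition is unique. He also showed that $a_c(G)=\infty$ if simple random walk on $G$ is recurrent. The critical case is understood on trees; see \cite{BS} for the VRJP. We know of no published result on the critical case for other transitive graphs. The closest work on the transient phase is due to Rapenne \cite{Rap} and to Berger, Legrand, Poudevigne, and Sabot \cite{BLPS}. It concerns the integrability of the random environment of the VRJP on trees and on $\Z^d$.

Transitive graphs $G_k$ \emph{converge locally} to $G$ if there are radii $r_k\to\infty$ such that the rooted balls of radius $r_k$ in $G_k$ and $G$ are isomorphic. We fix such isomorphisms and use them as identifications. Schramm conjectured that the critical percolation probability is continuous along such sequences, provided that it is less than one on each $G_k$. This was proved by Easo and Hutchcroft \cite{EH}; a first case, for graphs of large girth, is in \cite{BNP}. Tessera and Tointon \cite[Corollary 1.13]{TT} proved that the escape probability of simple random walk is continuous on the set of transient transitive graphs.

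\subsection{Locality for reinforced walks}\label{sec:results}

All statements below hold for both the VRJP and the ERRW.

\begin{theorem}[Main result: Locality of the escape probability]\label{thm:main}
Let $G_k$ be transient transitive graphs converging locally to a transitive graph $G$, and let $a_k\to a\in(0,\infty)$. Then
\[
\theta(G_k,a_k)\longrightarrow\theta(G,a).
\]
If $\theta(G,a)>0$, then moreover, for every $r_0$, the sequence of all visits of the jump chain to $B_{r_0}$ converges in total variation.
\end{theorem}

In words, if the walk on $G$ is transient, no feature of $G_k$ at a large distance can send the walk back to the origin with appreciable probability. We assume neither amenability nor unimodularity, and $a$ may be arbitrarily close to $a_c(G)$. Transience of the graphs $G_k$ is necessary, as the example $\Z^2\times\Z/k\Z\to\Z^3$ shows.

\begin{corollary}\label{cor:main}\mbox{}
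\begin{itemize}
\item[(a)] On every transitive graph with $a_c(G)<\infty$, the walk is recurrent at $a=a_c(G)$.
\item[(b)] If transient transitive graphs $G_k$ converge locally to $G$, then $\limsup_ka_c(G_k)\le a_c(G)$.
\end{itemize}
\end{corollary}

\begin{theorem}[Large girth]\label{thm:girth}
Let $D\ge3$ and let $\T_D$ be the $D$-regular tree. Every transitive graph of degree $D$ satisfies $a_c(G)\ge a_c(\T_D)$. If $G_k$ are transient transitive graphs of degree $D$ whose girth tends to infinity, then $a_c(G_k)\to a_c(\T_D)$.
\end{theorem}

\paragraph{Remark.}
Corollary~\ref{cor:main}(b) is the analogue of the inequality that forms the main content of Schramm's conjecture. For percolation, the reverse inequality follows from sharpness of the phase transition. For reinforced walks, we prove the reverse inequality only when the limit is a tree. We do not prove it in general.

\paragraph{Plan of the article.}
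Section~\ref{sec:env} associates to each finite set $A$ a function $\Phi_A(\lambda)$, which is small when $A$ is well connected to infinity. It determines the law of the random capacity of $A$ under the mixing measure rooted at \emph{any} point of $A$. It is also submultiplicative in $\lambda$, because reinforcement only increases the weights.

Section~\ref{sec:proof} shows that if $\Phi$ is small for one ball, then it is very small for all large sets. Applied to the range of the walk, this rules out late returns. In turn, $\Phi$ for the ball is then close to a local quantity. A continuity argument in a killing rate closes the circle. Appendix~\ref{sec:flows} constructs the flows needed to avoid the weak edges of model (E).

\section{The random environment}\label{sec:env}

\subsection{The mixing measure rooted at a vertex}

A \emph{network} consists of a finite set $U$, symmetric weights $W_{xy}\ge0$ on $U$, and weights $W_{x\delta}=\eta_x\ge0$ to an additional vertex $\delta$. We require that every vertex is connected to $\delta$ by edges of positive weight. For $\beta\in\mathbb R^U$, let $H=2\operatorname{diag}(\beta)-W$ and
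\begin{equation}\label{eq:nu}
\nu^{W,\eta}(d\beta)=\Big(\frac2\pi\Big)^{|U|/2}\frac{1_{\{H>0\}}}{\sqrt{\det H}}\,
e^{-\frac12\sk{1,H1}-\frac12\sk{\eta,H^{-1}\eta}+\sk{1,\eta}}\,d\beta .
\end{equation}
This is a probability measure for every $\eta\ge0$ \cite{STZ,SZ,LW}. Diagonal entries of $W$ only translate $\beta$, so we may discard them. We often write just $\nu$. Set $\psi=H^{-1}\eta$, which is positive, and $\psi_\delta=1$.

\begin{fact}\label{fact}\mbox{}
\begin{itemize}
\item[(a)] {\rm(\cite[Lemma 5]{SZ}, \cite{LW})} Let $A\subseteq U$ and $A^c=U\setminus A$. Under $\nu$, the law of $\beta_{A^c}$ is \eqref{eq:nu} on $A^c$, with $\eta$ replaced by $\eta+W1_A$. Given $\beta_{A^c}$, the law of $\beta_A$ is $\nu^{\check W,\check\eta}$, where
\[
\check W=W_{AA}+W_{AA^c}H_{A^c}^{-1}W_{A^cA},\qquad
\check\eta=\eta_A+W_{AA^c}H_{A^c}^{-1}\eta_{A^c}.
\]
Here $H_{A^c}$ is the restriction of $H$ to $A^c$. Its inverse has nonnegative entries.
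\item[(b)] {\rm(\cite{ST,STZ}; in this form \cite[Lemma 2.1]{MRT})} For $x\in U$, the measure $\rho_x=\psi_x\,\nu$ is a probability measure. Consider the VRJP started at $x$ and stopped at the hitting time $\zeta$ of $\delta$. In the time scale $\sum_y(L_y^2-1)$, it is the mixture under $\rho_x$ of the Markov jump processes with rates $\frac12W_{yz}\psi_z/\psi_y$ from $y$ to $z$.
\end{itemize}
\end{fact}

In part (a), $\check H=2\operatorname{diag}(\beta_A)-\check W$ is a Schur complement of $H$, and $\psi_A=\check H^{-1}\check\eta$. In part (b), the total jump rate at $y$ is $\beta_y$, and the jump chain is the random walk with conductances
\[
c_{yz}=W_{yz}\psi_y\psi_z .
\]

We record two changes of variables in \eqref{eq:nu}. Sums over edges include the edges to $\delta$. First, the map $t=\log\psi\mapsto2\beta$ has Jacobian $\det H$ in absolute value. Hence $t$ has the density
\begin{equation}\label{eq:t}
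(2\pi)^{-|U|/2}\sqrt{\det H}\,\exp\Big(-\sum_{\{x,y\}}W_{xy}(\cosh(t_x-t_y)-1)\Big).
\end{equation}
Second, let $L\in[1,\infty)^U$, $L_\delta=1$, $W^L_{xy}=W_{xy}L_xL_y$, and $\eta^L_x=\eta_xL_x$. With $\beta'_x=L_x^2\beta_x$,
\begin{equation}\label{eq:scaling}
e^{-\sum_x(L_x^2-1)\beta_x}\,\nu^{W,\eta}(d\beta)
=\frac{e^{-\sum_{\{x,y\}}W_{xy}(L_xL_y-1)}}{\prod_xL_x}\,\nu^{W^L,\eta^L}(d\beta').
\end{equation}
The new field is $\psi'_x=\psi_x/L_x$, so the conductances do not change.

\begin{lemma}[Restarting]\label{le:restart}
Let $T$ be a stopping time of the VRJP and $L=L(T)$. Condition on the path up to $T$, on the event $\{T<\zeta\}$.
\begin{itemize}
\item[(a)] Up to a time change, the future is a VRJP with weights $W^L,\eta^L$ and local times $L_x(\cdot)/L_x$.
\item[(b)] If $T$ is a jump time determined by the jump chain, the conductances have the same law as under $\rho_{Y_T}$ in the network $(W^L,\eta^L)$.
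\end{itemize}
\end{lemma}

This is the known conjugacy property of the VRJP. We include the proof.

\begin{proof}
Per unit of $L_x(\cdot)/L_x$, the jump rate from $x$ to $y$ is $W^L_{xy}L_y(\cdot)/L_y$. This gives (a). Given $\beta$, the density of a path from $x$ to $Y_T$ depends on $\beta$ only through the factor $(\psi_{Y_T}/\psi_x)e^{-\sum_y(L_y^2-1)\beta_y}$. Multiplying by $\rho_x=\psi_x\nu$ and applying \eqref{eq:scaling} gives (b).
\end{proof}

\subsection{Effective weights and capacities}

For $\emptyset\ne A\subseteq U$, let $\capa(A)$ be the effective conductance between $A$ and $\delta$ for the conductances $c$. With $\check\eta$ from Fact~\ref{fact}(a), define
\[
w_A=\sum_{x\in A}\check\eta_x,\qquad \phi_A(\lambda)=E_\nu\big[e^{-(\lambda-1)w_A}\big],\quad\lambda\ge1 .
\]
The \emph{effective weight} $w_A$ depends only on $\beta_{A^c}$.

\begin{lemma}[Law of the capacity]\label{le:cap}
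For $x\in A$ and $\lambda\ge1$,
\begin{align}
E_\nu\big[e^{-\frac12(\lambda^2-1)\capa(A)}\,\big|\,\beta_{A^c}\big]&=e^{-(\lambda-1)w_A},\label{eq:cap-nu}\\
E_{\rho_x}\big[e^{-\frac12(\lambda^2-1)\capa(A)}\big]&=\lambda^{-1}\phi_A(\lambda).\label{eq:cap-rho}
\end{align}
Moreover, the VRJP started at $x$ satisfies
\begin{equation}\label{eq:loctime}
P_x(L_x(\zeta)\ge\lambda)=\phi_{\{x\}}(\lambda).
\end{equation}
\end{lemma}

\begin{proof}
From $y\in A^c$, the walk with conductances $c$ reaches $\delta$ before $A$ with probability $(H_{A^c}^{-1}\eta_{A^c})_y/\psi_y$. Therefore
\[
\capa(A)=\sk{\check\eta,\psi_A}=\sk{\check\eta,\check H^{-1}\check\eta}.
\]
By \eqref{eq:nu},
\[
e^{-\frac12(\lambda^2-1)\capa(A)}\,\nu^{\check W,\check\eta}=e^{-(\lambda-1)w_A}\,\nu^{\check W,\lambda\check\eta}.
\]
Taking total masses gives \eqref{eq:cap-nu}. Under $\nu^{\check W,\lambda\check\eta}$, the variable $\lambda\psi_x$ has mean one. This gives \eqref{eq:cap-rho}.

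Now let $A=\{x\}$. Given $\beta$, the variable $L_x(\zeta)^2-1$ is exponential with rate $\capa(\{x\})/(2\psi_x^2)=\check H/2$. The left side of \eqref{eq:loctime} is thus $E_\nu[\psi_xe^{-(\lambda^2-1)\check H/2}]$. Condition on $\beta_{A^c}$ and apply \eqref{eq:scaling} to the one-vertex network, with $L_x=\lambda$.
\end{proof}

We note three consequences. First, by \eqref{eq:cap-nu}, given $\beta_{A^c}$ the variable $\capa(A)/w_A$ is inverse Gaussian with mean $1$ and shape $w_A$. It is a convex combination of the $\psi_x$, $x\in A$. Its conditional moment of order $-4$ is a polynomial of degree four in $1/w_A$. Thus
\begin{equation}\label{eq:IG}
E_\nu\big[(\capa(A)/w_A)^{-4}\big]\le C\big(1+E_\nu[w_A^{-4}]\big).
\end{equation}
Second, $e^{-w}\le1/w$ and the conditional Jensen inequality give
\begin{equation}\label{eq:phi-res}
\phi_A(2)\le E_\nu[1/\capa(A)].
\end{equation}
Third, differentiate \eqref{eq:cap-rho} at $\lambda=1$ and use $H_{A^c}^{-1}\eta_{A^c}\le\psi_{A^c}$. This gives
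\begin{equation}\label{eq:cap-mean}
E_{\rho_x}[\capa(A)]=1+E_\nu[w_A]\le1+\sum_{y\in A}\ \sum_{z\in A^c\cup\{\delta\}}W_{yz}.
\end{equation}

The next lemma is a variant, for Laplace transforms, of the monotonicity theorem of \cite{Pou}. The reduction to two vertices is taken from there.

\begin{lemma}[Monotonicity]\label{le:mono}
$\phi_A(\lambda)$ is nonincreasing in each $W_{xy}$ and each $\eta_x$.
\end{lemma}

\begin{proof}
Let $h=W_{A^cA}1$ and $s=\lambda-1$. Then
\[
w_A=\sum_{x\in A}\eta_x+\sk{h,H_{A^c}^{-1}\eta_{A^c}},
\]
and $\beta_{A^c}$ has the law \eqref{eq:nu} with boundary weights $h+\eta$. It suffices to vary $h_i$, $\eta_i$, or $W_{ij}$ for $i,j\in A^c$.

Let $S=\{i\}$ in the first two cases and $S=\{i,j\}$ in the third. Condition on $\beta_{A^c\setminus S}$, whose law does not involve the varied parameter. Let $k,k'\in[0,\infty)^S$ be obtained from $h,\eta$ by the formula for $\check\eta$, and let $\check H$ be the Schur complement of $H_{A^c}$ on $S$. Then $w_A$ is $\sk{k,\check H^{-1}k'}$ plus a term depending neither on $\beta_S$ nor on the varied parameter. The conditional boundary weights are $k+k'$.

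For $S=\{i\}$, the normalization of \eqref{eq:nu} gives
\[
E\big[e^{-skk'/\check H}\big]=\exp\Big(k+k'-\sqrt{k^2+k'^2+2\lambda kk'}\Big).
\]
This is nonincreasing in $k$ and $k'$, which settles the first two cases.

For $S=\{i,j\}$, let $v=\check W_{ij}$ and
\[
M=kk^{\mathsf T}+k'k'^{\mathsf T}+\lambda(kk'^{\mathsf T}+k'k^{\mathsf T}).
\]
This matrix has nonnegative entries and determinant $(1-\lambda^2)\det(k,k')^2\le0$. Hence, with $g_i=\sqrt{M_{ii}}$ and $g_j=\sqrt{M_{jj}}$, we have $s'=M_{ij}-g_ig_j\ge0$. By \eqref{eq:nu},
\[
E\big[e^{-s\sk{k,\check H^{-1}k'}}\big]=e^{\sk{1,k+k'-g}}\,E_{\nu^{v,g}}\big[e^{-s'(\check H^{-1})_{ij}}\big].
\]
We must show that the last expectation is nonincreasing in $v$. If $g_ig_j=0$ or $v=0$, it equals one. Otherwise, $g_ig_j(\check H^{-1})_{ij}$ has the law of the effective weight $w_{\{z\}}$ in the path $z,i,j,\delta$ with edge weights $g_i,v,g_j$.

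We claim that this law is symmetric in the three weights. On a path, the matrix-tree theorem and \eqref{eq:t} show that $\psi_z$ is a product of three independent inverse Gaussian variables of mean one, whose shapes are the edge weights. So the law of $\psi_z$ is symmetric. On the other hand, given $w_{\{z\}}$, the variable $\psi_z$ is inverse Gaussian with shape $w_{\{z\}}$. Hence
\[
(\psi_z-1)^2/\psi_z=N^2/w_{\{z\}}\quad\text{in law},
\]
where $N$ is an independent standard normal variable. The characteristic function of $\log N^2$ has no zeros. Therefore the law of $\psi_z$ determines that of $w_{\{z\}}$, and the claim follows.

We may thus exchange $v$ and $g_i$. Monotonicity in the weight at the end of the path is the case already proved.
\end{proof}

\subsection{The set function on an infinite graph}

Let $G$ be a transitive graph with weights as in (V) or (E). For finite $\Lambda\subset V$ and $\eps\ge0$, consider the network $U=\Lambda$ with
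\[
\eta_x=\eps+\sum_{y\notin\Lambda}W_{xy}.
\]
Its VRJP is the VRJP on $G$, killed at rate $\eps$ and on leaving $\Lambda$. For $A\subseteq\Lambda$, let $\phi_A^{\Lambda,\eps}$ be the corresponding function $\phi_A$. It depends on $W$.

Let $G/A$ be the graph in which $A$ is merged into one vertex $[A]$. We delete loops and keep parallel edges. By Fact~\ref{fact}(a), merging $A$ does not change the law of $w_{A'}$ for any $A'\supseteq A$. Consider the VRJP on $G/A$ started at $[A]$, killed at rate $\eps|A|$ at $[A]$ and at rate $\eps$ elsewhere. By \eqref{eq:loctime}, $\phi_A^{\Lambda,\eps}(\lambda)$ is the probability that $L_{[A]}$ reaches $\lambda$ before this process is killed or leaves $\Lambda$. It increases with $\Lambda$, and we set
\[
\phi^\eps_A(\lambda)=\lim_{\Lambda\uparrow V}\phi_A^{\Lambda,\eps}(\lambda),\qquad
\Phi^\eps_A(\lambda)=\E[\phi^\eps_A(\lambda)].
\]
The same description shows that
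\begin{equation}\label{eq:eps}
\Phi^\eps_A(2)=\E[e^{-\eps\sigma};\,\sigma<\infty]
\end{equation}
for a random variable $\sigma\ge1$ that does not depend on $\eps$. Namely, $\sigma$ is $|A|-1$ plus the time at which the process without killing reaches $L_{[A]}=2$, and $\sigma=\infty$ if this does not happen after finitely many jumps.

\begin{lemma}[Reinforcement increases the weights]\label{le:sub}
Let $T<\zeta$ be a stopping time of the killed VRJP on $G/A$, and let $L=L(T)$. Under $\P$, given the path up to $T$, the family $W^L$ stochastically dominates the original law of $W$. Consequently,
\begin{equation}\label{eq:sub}
\Phi_A^\eps(\lambda\lambda')\le\Phi_A^\eps(\lambda)\,\Phi_A^\eps(\lambda').
\end{equation}
\end{lemma}

\begin{proof}
The domination is clear in model (V). In model (E), let $n_e$ be the number of crossings of $e$. The density of the path depends on $W$ through
\[
\prod_{e=\{x,y\}}W_e^{n_e}e^{-W_e(L_xL_y-1)}.
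\]
So the $W^L_e$ are conditionally independent with laws $\mathrm{Gamma}(a+n_e,1)$.

For \eqref{eq:sub}, work in a finite $\Lambda$ and restart when $L_{[A]}$ reaches $\lambda$. The process is then at $[A]$, and the new killing rates are at least the old ones. Lemmas~\ref{le:restart}(a) and~\ref{le:mono} give the inequality. Then let $\Lambda\uparrow V$.
\end{proof}

\begin{lemma}\label{le:dichotomy}
If $\Phi^0_{\{o\}}(\lambda)<1$ for some $\lambda$, then $\theta>0$ and almost surely every vertex is visited finitely often. Otherwise, $\theta=0$ and almost surely $o$ is visited infinitely often. In particular, $\theta(G,a)>0$ for all $a>a_c(G)$.
\end{lemma}

\begin{proof}
Suppose first that $\theta=0$. Given the environment, the number of visits to $o$ before leaving $\Lambda$ is geometric. The mean of its success parameter tends to $\theta=0$ as $\Lambda\uparrow V$. Hence $o$ is visited infinitely often.

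If $\theta>0$, the total local time at $o$ is finite with positive probability, so $\Phi^0_{\{o\}}(\lambda)<1$ for some $\lambda$.

Conversely, suppose that $\Phi^0_{\{o\}}(\lambda)<1$. Restart at the first visit to a vertex $y$. By Lemmas~\ref{le:mono} and~\ref{le:sub}, the total local time at $y$ exceeds $\lambda^j$ with probability at most $\Phi^0_{\{o\}}(\lambda)^j$. So all total local times $L_y(\infty)$ are finite. The compensator of the number of jumps from $x$ is at most $\sum_yW_{xy}L_x(\infty)L_y(\infty)$, so this number is finite. By the first paragraph, $\theta>0$.

The last claim holds because $\Phi^0_{\{o\}}$ is nonincreasing in $a$, by Lemma~\ref{le:mono}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Large balls and large sets}

The first lemma will be used only on the limit graph. It requires no uniformity.

\begin{lemma}\label{le:balls}
If $\theta(G,a)>0$, then $\Phi^0_{B_r}(2)\to0$ as $r\to\infty$.
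\end{lemma}

\begin{proof}
Take $\eps=0$ and $\Lambda\supseteq B_r$, and sample the environment from $\rho_o$. Let $S_r$ be the sphere of radius $r$. Let $q$ be the probability, in this environment, that the walk from $o$ returns to $o$ after reaching $S_r$. By Lemma~\ref{le:dichotomy}, the overall mean of $q$ tends to zero as $r\to\infty$, uniformly in $\Lambda$.

Counting visits to $o$ shows that the effective resistance between $o$ and $S_r$ is $(1-q)/\capa(\{o\})$. Shorting $S_r$ therefore gives
\[
\frac1{\capa(\{o\})}\ge\frac{1-q}{\capa(\{o\})}+\frac1{\capa(B_r)},
\]
that is, $\capa(B_r)\ge\capa(\{o\})/q$. For $t\le1$, formula \eqref{eq:cap-rho} with $\lambda=t^{-1/2}$ yields $\rho_o(\capa(\{o\})\le t)\le2\sqrt t$. Hence $\capa(B_r)\to\infty$ in probability, uniformly in $\Lambda$. The claim follows from \eqref{eq:cap-rho} with $A=B_r$ and $\lambda=2$.
\end{proof}

The geometry of the graph enters only through the following theorem, which is proved in the appendix. A bond percolation is \emph{$R$-dependent} if its restrictions to edge sets at distance more than $R$ are independent.

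\begin{theorem}[Flows from large sets]\label{thm:flows}
For all $D,R$ there is $p_0>0$, and for all $D,R,M$ there is a sequence $\gamma_0(n)\downarrow0$, such that the following holds. Let $G$ be a transient transitive graph of degree $D$. Let $\omega$ be an $R$-dependent bond percolation in which each edge is closed with probability at most $p_0$. Let $\ell:V\to[1,\infty)$ be random with $\E[\ell_o^{20}]\le M$, and suppose that the law of $(\omega,\ell)$ is invariant under automorphisms.

Then, for every finite nonempty $A$, with probability at least $1-\gamma_0(|A|)$ there is a unit flow $J$ from $A$ to infinity on the open edges such that
\[
\cE(J):=\sum_{e=\{x,y\}}J(e)^2(\ell_x+\ell_y)\le\gamma_0(|A|).
\]
\end{theorem}

\begin{lemma}[From one ball to all large sets]\label{le:sets}
Fix $D$, $r$, and a compact interval $I\subset(0,\infty)$. There is a sequence $\gamma(n)\downarrow0$ with the following property. If $G$ is a transient transitive graph of degree $D$, $a\in I$, $\eps\in[0,100]$, and
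\begin{equation}\label{eq:apriori}
\Phi^\eps_{B_r}(2)\le2^{-100},
\end{equation}
then $\Phi_A^\eps(2)\le\gamma(|A|)$ for all finite nonempty $A\subset V$.
\end{lemma}

\begin{proof}
Constants depend only on $D,r,I$. Let $\ell_x$ be the fourth moment, given $W$, of the total local time at the starting vertex of the killed VRJP on $G/B_r(x)$. By \eqref{eq:apriori} and \eqref{eq:sub}, this local time exceeds $2^j$ with $\P$-probability at most $2^{-100j}$. Jensen's inequality gives $\E[\ell_x^{20}]\le2^{81}$. By \eqref{eq:loctime}, in every volume $\Lambda\supseteq B_r(x)$,
\begin{equation}\label{eq:w-ell}
E_\nu\big[w_{B_r(x)}^{-4}\big]\le\ell_x .
\end{equation}

Call $\{x,y\}$ open if all edges meeting $B_r(x)\cup B_r(y)$ have weights in $[\kappa,1/\kappa]$. This percolation is $(2r+4)$-dependent. Choose $\kappa>0$ so small that Theorem~\ref{thm:flows} applies for all $a\in I$.

Fix $\Lambda\supseteq A$ and set $\psi=1$ outside $\Lambda$. We claim that every endpoint $x$ of an open edge satisfies
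\begin{equation}\label{eq:neg}
E_\nu[\psi_x^{-2}]\le C\ell_x .
\end{equation}
We may assume that $x\in\Lambda$. Write $B=B_r(x)$ and
\[
\Pi=\Big(1+\kappa^{-1}\sum_{y\in B\cap\Lambda}2\beta_y\Big)^r .
\]
By Fact~\ref{fact}(a), each $\beta_y$ here has the one-vertex law with boundary weight at most $100+D/\kappa$. Hence $E_\nu[\Pi^4]\le C$. The equation $H\psi=\eta$ gives $2\beta_y\psi_y\ge W_{yz}\psi_z$ for $y\in\Lambda$ and $z\sim y$. We apply this along geodesics from $x$. If $B\not\subseteq\Lambda$, we obtain $\psi_x\ge1/\Pi$. If $B\subseteq\Lambda$, we obtain
\[
\psi_x\ge\Pi^{-1}\max_B\psi\ge\Pi^{-1}\capa(B)/w_B .
\]
Now \eqref{eq:neg} follows from the Cauchy--Schwarz inequality, \eqref{eq:IG}, and \eqref{eq:w-ell}.

By \eqref{eq:neg}, $E_\nu[1/c_{xy}]\le C(\ell_x+\ell_y)$ for every open edge. Fix $W$ such that the flow $J$ of Theorem~\ref{thm:flows} exists. Restricted to the edges meeting $\Lambda$, it is a unit flow from $A$ to $\delta$. By \eqref{eq:phi-res} and Thomson's principle,
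\[
\phi_A^{\Lambda,\eps}(2)\le E_\nu[1/\capa(A)]\le C\cE(J)\le C\gamma_0(|A|).
\]
Letting $\Lambda\uparrow V$ and averaging over $W$, we can take $\gamma=(C+1)\gamma_0$.
\end{proof}

\subsection{Late returns}

Let $B\subseteq K$ be finite nonempty sets. Consider the VRJP on $G/B$ started at $[B]$, with killing parameter $\eps$. Let $T_n$ be the first time at which it has visited $n$ vertices outside $B$.

\begin{lemma}\label{le:return}
For all $u\ge1$, the $\P$-probability that the process survives until $T_n$ and visits $K$ at or after $T_n$ is at most
\begin{equation}\label{eq:return}
\frac{2+|K|(\eps+Da)}u+e^{2u^3}\sup_{|A|\ge n}\Phi_A^\eps(2).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the bound in each finite $\Lambda\supseteq K$. Given the environment, let $f(x)$ be the probability of reaching $K$ from $x$ before $\delta$. The probability of visiting $\{f<1/u\}$ and then $K$ is at most $1/u$. By \eqref{eq:cap-mean}, the probability that $\capa(K)>u$ is at most $(1+|K|(\eps+Da))/u$.

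Suppose that the event in the lemma occurs and neither of these two events does. Let $A$ be the range at time $T_n$, including $B$. Then $f\ge1/u$ on $A$. The Dirichlet principle with the test function $\min(uf,1)$ gives
\[
\capa(A)\le u^2\capa(K)\le u^3 .
\]

It remains to bound the probability of this last inequality. Condition on $W$ and on the path up to $T_n<\zeta$. By Lemma~\ref{le:restart}(b), the environment is that of the network $(W^L,\eta^L)$ rooted at $Y_{T_n}$. Since $Y_{T_n}\in A$, formula \eqref{eq:cap-rho} applies. The conditional mean of $e^{-\frac32\capa(A)}$ is therefore $\frac12\phi_A(2)$, computed in this network. Now average over $W$ given the path. By Lemmas~\ref{le:mono} and~\ref{le:sub}, the result is at most $\frac12\Phi_A^\eps(2)$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The proof uses a continuity argument in $\eps$. An argument of this type was used by Disertori, Spencer, and Zirnbauer \cite{DSZ} for large weights on $\Z^d$.

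\begin{proof}[Proof of Theorem \ref{thm:main}]
The law of the first $j$ jumps and holding times depends only on a finite ball. Its density is continuous in $a$, so the law is continuous in total variation. Without killing, the walk leaves every finite set after finitely many jumps, by Fact~\ref{fact}(b). Hence, for each $n$, the path up to $T_n$ converges in total variation as $k\to\infty$. This holds both on $G_k$ and on $G_k/B_r$.

Since $\theta$ is the infimum over $j$ of the probability of no return in $j$ steps, we obtain $\limsup_k\theta(G_k,a_k)\le\theta(G,a)$. This proves the theorem if $\theta(G,a)=0$.

Suppose now that $\theta(G,a)>0$. We may assume that all $G_k$ have degree $D$ and that $a_k\in I=[a/2,2a]$. By Lemma~\ref{le:balls}, choose $r$ such that
\[
\Phi^0_{B_r}(2)\le2^{-103}\quad\text{for }(G,a).
\]
Let $\gamma$ be given by Lemma~\ref{le:sets}. Choose first $u$ and then $n$ such that
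\begin{equation}\label{eq:choice}
\frac{2+|B_r|(100+2Da)}u+e^{2u^3}\gamma(n)\le2^{-102}.
\end{equation}
On $G/B_r$ without killing, the event $\{L_{[B_r]}(T_n)\ge2\}$ has probability at most $2^{-103}$. Hence, for all large $k$, its probability for $(G_k,a_k)$ is at most $2^{-102}$.

Fix such a $k$, and let $F(\eps)=\Phi^\eps_{B_r}(2)$ for $(G_k,a_k)$. We claim that, for $\eps\in[0,100]$,
\begin{equation}\label{eq:gap}
F(\eps)\le2^{-100}\quad\Longrightarrow\quad F(\eps)\le2^{-101}.
\end{equation}
Indeed, if the killed process reaches $L_{[B_r]}=2$, then either it does so before $T_n$, or it returns to $[B_r]$ after $T_n$. The first event has probability at most $2^{-102}$, because killing only makes it less likely. The second has probability at most $2^{-102}$, by Lemma~\ref{le:sets}, Lemma~\ref{le:return} with $B=K=B_r$, and \eqref{eq:choice}.

By \eqref{eq:eps}, $F$ is continuous on $[0,100]$ and $F(100)\le e^{-100}$. By \eqref{eq:gap}, it takes no value in $(2^{-101},2^{-100}]$. Therefore $F(0)\le2^{-101}$.

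Lemma~\ref{le:sets} now gives $\Phi^0_A(2)\le\gamma(|A|)$ on $G_k$, for all $A$ and all large $k$. Apply Lemma~\ref{le:return} with $\eps=0$, $B=\{o\}$, and $K=B_{r_0}$. It shows that the probability of visiting $B_{r_0}$ after $T_m$ tends to zero as $m\to\infty$, uniformly in large $k$. The same holds on $G$ by Lemma~\ref{le:dichotomy}. As the path up to $T_m$ converges in total variation, so does the sequence of all visits to $B_{r_0}$. In particular, $\theta(G_k,a_k)\to\theta(G,a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (a), recall from Section~\ref{sec:history} that $a_c(G)>0$, and that $a_c(G)<\infty$ forces $G$ to be transient. Apply Theorem~\ref{thm:main} with $G_k=G$ and $a_k\uparrow a_c(G)$. For (b), let $a>a_c(G)$. Then $\theta(G,a)>0$ by Lemma~\ref{le:dichotomy}, so $\theta(G_k,a)>0$ for large $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:girth}}

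For $w>0$, let
\[
m(w)=\sqrt{\frac w{2\pi}}\int_{\mathbb R}e^{-w(\cosh t-1)}\,dt=E\big[(1+N^2/(4w))^{-1/2}\big],
\]
where $N$ is standard normal. This is the moment of order $\frac12$ of the inverse Gaussian law with mean $1$ and shape $w$. It increases strictly from $0$ to $1$, and so does $\bar m(a)=\E[m(W_e)]$. On $\T_D$, the walk is transient if $(D-1)\bar m(a)>1$; see \cite{DV,BS} for model (V) and \cite{Pem} for model (E).

\begin{proof}[Proof of Theorem \ref{thm:girth}]
We show that $(D-1)\bar m(a)<1$ implies $\theta(G,a)=0$. We use an expansion in self-avoiding paths, as in \cite{DS,CZ}.

Take $\Lambda=B_n$ and $\eps=0$. By Cramer's rule,
\[
\psi_o=\sum_\pi\frac{\prod_{e\in\pi}W_e}{\det\check H_\pi}.
\]
Here $\pi$ runs over the self-avoiding paths from $o$ stopped on leaving $\Lambda$, and $\check H_\pi$ is the Schur complement of $H$ on $\pi\cap\Lambda$. Condition on $\beta$ outside $\pi$. By Fact~\ref{fact}(a), the new weights are at least the old ones. Use \eqref{eq:t} in the conditioned network, and keep only the original weights of the edges of $\pi$ in the exponent. This gives
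\[
E_\nu\big[(\det\check H_\pi)^{-1/2}\big]\le\prod_{e\in\pi}\frac{m(W_e)}{\sqrt{W_e}} .
\]
By subadditivity of the square root,
\[
\E E_\nu[m(w_{\{o\}})]=\E E_\nu\big[\sqrt{\psi_o}\,\big]\le\sum_{j>n}D(D-1)^{j-1}\bar m(a)^j\longrightarrow0 .
\]
So $w_{\{o\}}\to0$ in probability and $\Phi^0_{\{o\}}\equiv1$. By Lemma~\ref{le:dichotomy}, $\theta(G,a)=0$.

This proves $a_c(G)\ge a_c(\T_D)$. Graphs of degree $D$ and diverging girth converge locally to $\T_D$, so Corollary~\ref{cor:main}(b) gives the second claim.
\end{proof}

\appendix
\section{Flows on dense percolation clusters}\label{sec:flows}

Here we prove Theorem~\ref{thm:flows}. All constants and rates of convergence depend only on $D,R,M$. It suffices to construct a random flow $J$ from $A$ to infinity on the open edges such that, as $|A|\to\infty$,
\begin{equation}\label{eq:goal}
\P(J\text{ has strength at least }\tfrac12)\to1,\qquad\E[\cE(J)]\to0 .
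\end{equation}
We refer to \cite[Chapter 8]{LP} for unimodularity and the mass-transport principle.

\subsection{Unimodular graphs}

\begin{fact}\label{fact:geo}
There are $c_0>0$ and $b<\infty$, depending only on $D$, such that every transient transitive graph of degree $D$ has the following properties.
\begin{itemize}
\item[(a)] Every finite set $S$ has at least $c_0|S|^{2/3}$ boundary edges.
\item[(b)] At most $b^j$ minimal edge cutsets of size $j$ separate $o$ from infinity.
\end{itemize}
\end{fact}

Indeed, by \cite[Theorem 1.12]{TT}, a transitive graph either has at most quadratic growth, and is then recurrent, or satisfies $|B_n|\ge cn^3$ for all $n$ with a universal $c>0$. Part (a) follows from the Coulhon--Saloff-Coste inequality for transitive graphs \cite[Lemma 10.46]{LP}. Easo, Severo, and Tassion \cite{EST} prove (b) for any graph on which the escape probability of simple random walk is uniformly positive, with $b$ depending only on the lower bound. A universal lower bound is given by \cite[Corollary 1.3]{TT}.

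Call a cutset \emph{bad} if fewer than half of its edges are open. By $R$-dependence, a given cutset of size $j$ is bad with probability at most $2^jp_0^{cj}$. Choose $p_0$ so that this is at most $(10b)^{-j}$. Let $F_j$ be the set of vertices separated from infinity by a bad minimal cutset of size at least $j$. Then
\begin{equation}\label{eq:peierls}
\P(o\in F_j)\le\tfrac{10}9\,10^{-j}.
\end{equation}
For a finite connected set $S$, let $\partial_\infty S$ be the set of edges from $S$ to the infinite components of its complement. It is a minimal cutset separating each vertex of $S$ from infinity, and it has at least $c_0|S|^{2/3}$ edges.

Let $\cC$ be the union of the infinite open clusters. If $S$ is a finite open cluster, then $\partial_\infty S$ is bad. By \eqref{eq:peierls}, $\P(o\in\cC)\ge8/9$, and the size of a finite cluster has uniformly small tails. Hence $\{x\in\cC\}$ is uniformly approximated by local events. By $R$-dependence and Chebyshev's inequality,
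\begin{equation}\label{eq:half}
\P(|A\cap\cC|\ge|A|/2)\to1 .
\end{equation}

Let $P$ be the transition matrix of the walk that crosses each adjacent open edge with probability $1/(2D)$ and otherwise stays in place. It is symmetric. By mass transport, every nonnegative field $X$ that is jointly invariant with $\omega$ satisfies
\begin{equation}\label{eq:mtp}
\E\sum_yP^t(o,y)X_y=\E[X_o].
\end{equation}

\begin{lemma}\label{le:heat}
$\E[1_{\{o\in\cC\}}P^t(o,o)]\le C(t+1)^{-5/4}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $S\subseteq\cC\setminus F_j$ be finite and connected by open edges. If $|\partial_\infty S|\ge j$, at least half of $\partial_\infty S$ is open. Otherwise $c_0|S|^{2/3}<j$, and $S$ has at least one open boundary edge. In both cases, $S$ has at least $\frac{c_0}{2j}|S|^{2/3}$ open boundary edges. Summing over components extends this to all finite $S\subseteq\cC\setminus F_j$.

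This isoperimetric inequality implies the Nash inequality
\[
\|f\|_2^{10/3}\le Cj^2\sk{f,(1-P)f}\,\|f\|_1^{4/3}
\]
for $f$ finitely supported in $\cC\setminus F_j$. It follows that the walk on $\cC$ killed on $F_j$ has return probabilities at most $Cj^3t^{-3/2}$ for $t\ge1$. Both implications are standard; see \cite{Var} and \cite[Section 14]{Woe}. By \eqref{eq:mtp}, the averaged probability of visiting $F_j$ by time $t$ is at most $(t+1)\P(o\in F_j)$. Take $j=\lceil3\log_{10}(t+1)\rceil$ and use \eqref{eq:peierls}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} for unimodular $G$]
For $x\in V$ and $k\ge0$, let
\[
f_k^x=1_{\{x\in\cC\}}\sum_{t=2^k-1}^{2^{k+1}-2}P^t(x,\cdot),\qquad
J_k^x(y,z)=\frac{f_k^x(y)-f_k^x(z)}{2D}\,1_{\{\{y,z\}\text{ open}\}} .
\]
For $x\in\cC$, the divergence of $J_k^x$ is
\[
(1-P)f_k^x=P^{2^k-1}(x,\cdot)-P^{2^{k+1}-1}(x,\cdot).
\]
Therefore Lemma~\ref{le:heat} gives
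\[
\E\sum_eJ_k^x(e)^2\le\E\sk{f_k^x,P^{2^k-1}(x,\cdot)}\le C2^{-k/4}.
\]
So the edges with $\ell_y+\ell_z\le2^{k/8}$ contribute at most $C2^{-k/8}$ to $\E[\cE(J_k^x)]$. On the other edges, use $J_k^x(y,z)^2\le2^k(f_k^x(y)+f_k^x(z))$ and apply \eqref{eq:mtp} to
\[
X_y=\sum_{z\sim y}(\ell_y+\ell_z)1_{\{\ell_y+\ell_z>2^{k/8}\}} .
\]
The moment assumption gives $\E[X_o]\le C2^{-19k/8}$, so these edges contribute at most $C4^k2^{-19k/8}$. Altogether, $\E[\cE(J_k^x)]\le C2^{-k/8}$.

Let $J_k=|A|^{-1}\sum_{x\in A}J_k^x$. Each edge lies in the support of at most $N_k=2D^{2^{k+1}}$ of the summands. By the Cauchy--Schwarz inequality,
\[
\E[\cE(J_k)]\le C\min(1,N_k/|A|)\,2^{-k/8}.
\]
By Minkowski's inequality, $J=\sum_kJ_k$ converges and $\E[\cE(J)]\to0$ as $|A|\to\infty$. Since $P^t(x,y)\to0$ for $x\in\cC$, the divergence of $J$ is $|A|^{-1}1_{A\cap\cC}$. Together with \eqref{eq:half}, this proves \eqref{eq:goal}.
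\end{proof}

\subsection{Nonunimodular graphs}

In this case we use the method of paths with exponential intersection tails \cite{BPP}.

Since $G$ is nonunimodular, some orbit of oriented edges has out-degree $d$ larger than its in-degree $d'$. The modular function changes by a fixed factor, different from one, along each edge of this orbit. Hence directed paths are self-avoiding, and all directed paths between two given vertices have the same length.

Let $Q$ be the transition matrix of the walk that follows a uniformly chosen outgoing edge. Its column sums equal $d'/d\le\alpha:=1-1/D$. Thus
\begin{equation}\label{eq:Q}
\|\mu Q\|_2^2\le\alpha\|\mu\|_2^2\quad\text{for all }\mu\in\ell^2(V).
\end{equation}
The number $N$ of meetings of two independent such walks from the same vertex is geometric. By \eqref{eq:Q}, its mean is at most $D$. Choose $s\in(\sqrt\alpha,1)$, depending only on $D$, such that $E[s^{-6N}]\le2$. By \cite{LSS}, if $p_0$ is small enough, $\omega$ dominates Bernoulli percolation with parameter $s$. We couple the two, and from now on ``open'' refers to the Bernoulli percolation.

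\begin{proof}[Proof of \eqref{eq:goal} for nonunimodular $G$]
Multiply by $s^{-k}$ the probability, given the percolation, that the first $k$ edges of the walk from $x$ are open. This is a martingale in $k$ with mean one. Its fourth moment is at most $E[s^{-6N}]\le2$, by H\"older's inequality over the six pairs among four walks. Its limit $Z_x$ satisfies
\[
\E[Z_x]=1,\qquad\E[Z_x^4]\le2,\qquad Z_x=\frac1{sd}\sum_{x\to y\text{ open}}Z_y .
\]
Moreover, $\operatorname{Cov}(Z_x,Z_y)$ is at most twice the probability that independent walks from $x$ and $y$ intersect. Let $\mu$ be the uniform distribution on $A$. By \eqref{eq:Q},
\begin{equation}\label{eq:var}
\operatorname{Var}\sk{\mu,Z}\le2\sum_{j,k\ge0}\sk{\mu Q^j,\mu Q^k}\le C/|A| .
\end{equation}

Let $\mu_k(y)$ be $s^{-k}$ times the probability that the walk started from $\mu$ is at $y$ after $k$ steps and has used only open edges. On an open directed edge $y\to z$, set
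\[
J(y,z)=\frac{Z_z}{sd}\sum_{k\ge0}\mu_k(y).
\]
The outflow at $y$ is $Z_y\sum_{k\ge0}\mu_k(y)$, and the inflow is $Z_y\sum_{k\ge1}\mu_k(y)$. So $J$ is a flow from $A$ to infinity of strength $\sk{\mu,Z}$. The first part of \eqref{eq:goal} follows from \eqref{eq:var}.

Finally, $J(y,z)\le g(y)Z_z$ for the deterministic function $g=\sum_ks^{-k-1}\mu Q^k$, and $\|g\|_2^2\le C/|A|$ by \eqref{eq:Q}. The Cauchy--Schwarz inequality gives $\E[Z_z^2(\ell_y+\ell_z)]\le C$. Hence $\E[\cE(J)]\le C/|A|$.
\end{proof}

\end{document}
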